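# Genus is a quasi-isometry invariant of big mapping class groups and of surface homeomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S_g$ be the closed oriented surface of genus $g$, and let $\Sigma_g$ be $S_g$ minus a Cantor set. We prove that the groups $\mathrm{Map}(\Sigma_g)$ are pairwise non-quasi-isometric. In particular, big mapping class groups have infinitely many quasi-isometry types. We also prove that the groups $\mathrm{Homeo}(S_g)$, $g\ge2$, are pairwise non-quasi-isometric.

## 1. Introduction

A Polish group generated by a coarsely bounded (CB) set has a well-defined quasi-isometry type [Ros]. This applies to homeomorphism groups of closed surfaces [MRo] and to many mapping class groups of infinite-type surfaces [MRa]. In finite type, the quasi-isometry type of the mapping class group determines the surface, with a few exceptions [BKMM]. In infinite type the classification is open; see [K3, Problem 2.46(b)], [AV, Question 4.11] and the introduction of [DHL].

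**Previous results.**

- Mann–Rafi [MRa] determined which tame surfaces have bounded mapping class group. Schaffer-Cohen [SC] found an unbounded hyperbolic example.
- The unbounded groups have infinite asymptotic dimension (Grant–Rafi–Verberne [GRV], Kopreski–Shaji [KS]).
- Bar-Natan–Qing–Rafi [BQR] proved infinite coarse rank and at most quadratic divergence at high end complexity.
- Bar-Natan–Verberne [BV] proved that, for stable surfaces, each CB-generated group is bounded, unbounded hyperbolic, or of infinite coarse rank.
- The identity components $\mathrm{Homeo}_0(S_g)$, $g\geq1$, coarsely contain every separable metric space (Mann–Rosendal [MRo]).
- For homeomorphism groups of countable Stone spaces, all unbounded CB-generated examples are quasi-isometric (Domat–Hoganson–Lyman [DHL]).

These results distinguish only a few classes. To my knowledge, no infinite family of pairwise non-quasi-isometric big mapping class groups was known, and no two of the groups $\mathrm{Homeo}(S_g)$, $g\ge2$, had been distinguished.

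**Theorem A.** For $g,g'\ge0$, the groups $\mathrm{Map}(\Sigma_g)$ and $\mathrm{Map}(\Sigma_{g'})$ are quasi-isometric if and only if $g=g'$.

**Theorem B.** For $g,g'\ge2$, the groups $\mathrm{Homeo}(S_g)$ and $\mathrm{Homeo}(S_{g'})$ are quasi-isometric if and only if $g=g'$.

**Theorem C.** Every quasi-isometry between groups in the families $\mathrm{Map}(\Sigma_g)$, $g\ge1$, and $\mathrm{Homeo}(S_g)$, $g\ge2$, induces a quasi-isometry of their curve graphs. These are the non-peripheral curve graph [BQR] and the fine curve graph [BHW], respectively.

Surfaces of infinite genus, $\mathrm{Homeo}(S_1)$ and the identity components are not treated here.

**Method.** The key idea of [BQR] is that twists about non-peripheral curves are undistorted, and that a chain of commuting twists carries a large twist along any path in the group. This uses connectedness of the curve graph. Using higher connectivity, we carry a large twist over any complex of dimension up to about $2g$ (§7). We then show that this is impossible in larger dimensions, even after applying a quasi-isometry (§§6, 8, 9).

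**Results used.**

**(R1)** [Har] The curve complex of a genus $g$ surface with $b$ punctures is homotopy equivalent to a wedge of spheres. Their dimension is $2g-2$ if $b=0$, is $2g-3+b$ if $g,b>0$, and is $b-4$ if $g=0$.

**(R2)** If $3g+b\ge5$, the curve complex is hyperbolic and pseudo-Anosov classes act loxodromically [MM]. Its boundary is $(3g+b-5)$-connected. For $g=0$ the boundary is the Nöbeling space of dimension $b-4$, so it contains spheres of all dimensions $\le b-4$ [Kla, Gab].

**(R3)** [RS, Theorem 7.1] Orbifold coverings induce quasi-isometric embeddings of curve complexes.

**(R4)** [DMS] A finite-type mapping class group has a synchronously fellow-travelling bicombing whose paths project to uniform unparametrized quasi-geodesics in the curve complex.

**(R5)** [Bow, Proposition 3.1] Suppose each pair of vertices $a,b$ of a graph lies in a connected subgraph $L(a,b)$. Suppose these subgraphs are uniformly bounded for $d(a,b)\le1$ and form uniformly slim triangles. Then the graph is hyperbolic, and each $L(a,b)$ is uniformly Hausdorff close to a geodesic.

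**(R6)** [Mic, Theorem 1.2] A lower semicontinuous map from a finite complex to an equi-locally contractible family of nonempty closed contractible subsets of a complete metric space has a continuous selection.

## 2. Markings and gates

We treat two cases together. Let $S=S_g$ and $\Sigma=S\setminus E$, where either

- $E=P=\emptyset$, $g\ge2$ and $G=\mathrm{Homeo}^+(S)$, which has index two in $\mathrm{Homeo}(S)$; or
- $E$ is a Cantor set, $P\subset E$ is a fixed pair of points, $g\ge1$ and $G=\mathrm{Map}(\Sigma)$.

Let $H$ be the group of orientation-preserving PL homeomorphisms of $\Sigma$. These extend to $S$. Let $H_P$ be the subgroup fixing $P$ pointwise.

A *graph* is a compact PL 1-complex $\Gamma\subset\Sigma$, not taken up to isotopy. Its *faces* are the components of $S\setminus\Gamma$. Its *complexity* $|\Gamma|$ is the least number of cells in a CW structure on it.

A disc in $S$ is *small* unless $E$ is nonempty and contained in it. A *curve* is a simple closed PL curve in $\Sigma$ that bounds no small disc. For $E\ne\emptyset$, these are the non-peripheral curves of [BQR]. A *marking* is a graph that meets every curve. A *spine* is a minimal marking.

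A graph is a marking exactly when it has a component whose faces are small discs. Indeed, the boundary components of a thin neighbourhood of a marking bound small discs. If every component of the marking lay in such a disc, the marking would miss a nonseparating curve. Likewise, if a connected graph contains a curve but is not a marking, then some boundary component of a thin neighbourhood is a curve.

Each face meets $E$ in a Cantor set or not at all. The classification of surfaces therefore gives:

**(F)** $H_P$ has finitely many orbits of graphs of bounded complexity. The same holds with boundedly many distinguished subgraphs of bounded complexity.

**Convention.** Unless stated otherwise, a graph named by one letter has bounded complexity. A union of two such graphs need not. Constants depend only on $\Sigma$ and on the complexity bounds of the data.

**Lemma 2.1.**

(a) If $\Gamma\cup y$ is a marking, there is a marking $z$ with $\Gamma\subset z\subset\Gamma\cup y$ and with $|z|$ bounded in terms of $|\Gamma|$ alone.

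(b) If $\Gamma\subset z\subset\Gamma\cup y$, $\Gamma\subset z'\subset\Gamma\cup y'$ and $|y\cup y'|$ is bounded, then $|z\cup z'|$ is bounded.

*Proof.* (a) Triangulate $\Gamma\cup y$ and take a minimal such subcomplex $z$. Then $z=\Gamma\cup z_0$, where $z_0$ is a component whose faces are small discs, and $z$ has no free ends outside $\Gamma$.

An edge outside $\Gamma$ lying between two different faces of $z_0$ could be deleted, unless these are the only two faces meeting $E$. So $z_0$ has at most one more face than $\Gamma\cap z_0$. Euler's formula now bounds $|z|$.

(b) The sets $z\setminus\Gamma$ and $z'\setminus\Gamma$ consist of boundedly many points and arcs of $y\cup y'$, all disjoint from $\Gamma$. ∎

Any bounded-complexity marking as in (a) is called a *gate* and is denoted $\pi_\Gamma y$. Taking $\Gamma=\emptyset$ shows that spines have uniformly bounded complexity.

Let $y,y'$ be spines, and let $a\subset y$ be a nonseparating curve. Triangulate $y\cup y'$ and delete the cells of $y$ one at a time, obtaining $y=I_0\supset\dots\supset I_m=\emptyset$. Do this so that $|I_j|$ is uniformly bounded and each $I_j$ either contains $a$ or is a subarc of $a$.

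We call the gates $\pi_{I_j}y'$ the *intermediate markings* from $y$ to $y'$. Adding one cell to a gate for $I_{j+1}$ gives a gate for $I_j$. So by (b), consecutive intermediate markings have union of uniformly bounded complexity.

Let $X$ be the graph whose vertices are spines, with $x,x'$ adjacent when $|x\cup x'|\le k_1$. Fix $k_1$ large enough that the preceding construction makes $X$ connected, and let $d$ be its metric. By (F), markings whose union has bounded complexity determine boundedly close points of $X$.

Write $x\doteq y$ when $d(x,y)$ is bounded. Write $s\lesssim t$ for $s\le ct+c$ with $c$ a constant. Lemma 2.1 gives:

- **(G1)** $d(\pi_\Gamma y,\pi_\Gamma y')\lesssim d(y,y')$.
- **(G2)** If $|\Gamma\cup y|$ is bounded, then $\pi_\Gamma y\doteq y$.
- **(G3)** If $\Gamma\subset\Gamma'$, then $\pi_{\Gamma'}\pi_\Gamma y\doteq\pi_{\Gamma'}y$.
- **(G4)** A gate may be chosen to contain boundedly many given arcs of $y$ whose interiors miss $\Gamma$.

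**Lemma 2.2.** Let $z$ be intermediate from $y$ to $y'$. Then $d(y,z)\lesssim d(y,y')$, and for every curve $\beta$,
$$d(\pi_\beta y,\pi_\beta z)\lesssim d(\pi_\beta y,\pi_\beta y').$$

*Proof.* Write $z=\pi_Iy'$ with $I\subset y$. The first bound follows from (G1) and (G2).

Put $\Gamma=\beta\cup((\pi_\beta z\setminus\beta)\cap I)$, which has bounded complexity. Then $\pi_\beta z$ is a gate $\pi_\Gamma y'\doteq\pi_\Gamma\pi_\beta y'$. By (G4) we may assume $\Gamma\subset\pi_\beta y$. Apply (G1) and (G2) again. ∎

## 3. The curve graph

Let $C$ be the graph whose vertices are curves, with edges for disjointness. Let $\mathcal C$ be the ordinary curve complex of $S\setminus P$. Taking isotopy classes gives a 1-Lipschitz map $C\to\mathcal C$.

The graph $C$ is connected. Every curve is disjoint from a nonseparating one. Standard surgery joins any two nonseparating curves through curves that consecutively cross at most once. Two curves crossing once are disjoint from the boundary of their neighbourhood, which is a curve.

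By (F), choosing a curve in each marking gives a coarsely Lipschitz map $X\to C$. We use it to define $d_C(x,y)$ and geodesics $[x,y]\subset C$ for markings.

The next proof adapts the bicorn arguments of Przytycki–Sisto [PS] and Rasmussen [Ras].

**Lemma 3.1.** $C$ is hyperbolic. The intermediate markings from $y$ to $y'$ are uniformly Hausdorff close in $C$ to $[y,y']$.

*Proof.* For nonseparating curves $a,b$, let $L(a,b)$ consist of $a$, $b$ and all nonseparating curves made of one arc of each.

If a curve $c$ meets an arc $I$, call the components of $c\setminus I$ its *$I$-returns*. Each closes up along $I$, and the resulting classes in $H_1(S;\mathbb Z/2)$ sum to $[c]$. So a nonseparating $c$ has a return with nonzero class.

Shrinking $I\subset a$ as in §2 and using (G4) shows that $L(a,b)$ is uniformly coarsely connected. It also shows that, for $a\subset y$ and $b\subset y'$, every intermediate marking is close to $L(a,b)$.

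*Slimness.* Let $\gamma=I\cup J\in L(a,b)$, and let $c$ be a nonseparating curve meeting $\gamma$. Choose an inclusion-minimal arc $e$ among the nonzero $I$-returns and $J$-returns of $c$. Say $e$ is an $I$-return, closing up to $\delta\in L(a,c)$. Let $e_0$ be $e$ with short ends removed.

If $e_0$ misses $J$, then $|\gamma\cup\delta|$ is bounded. Otherwise, by minimality, a thin neighbourhood $U$ of $J\cup e_0$ carries no nonzero homology class. So each component of $\partial U$ separates $S$, and each arc of $\gamma\setminus U$ closes up along $\partial U$. The resulting classes sum to $[\gamma]$, so one of these curves, $\theta$, is nonseparating. Both $|\theta\cup\gamma|$ and $|\theta\cup\delta|$ are bounded. In either case $d_C(\gamma,\delta)$ is bounded.

For each curve $\alpha$, fix a disjoint nonseparating curve $\alpha'$. If $\alpha,\beta$ are disjoint, choose a nonseparating $\delta$ missing both. Then $L(\alpha',\delta)$ misses $\alpha$ and $L(\delta,\beta')$ misses $\beta$. By slimness, $L(\alpha',\beta')$ is bounded.

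Now apply (R5) to uniform neighbourhoods of the sets $L(\alpha',\beta')$. The intermediate markings form a coarse path from $y$ to $y'$ near $[y,y']$, which gives the second claim. ∎

**Lemma 3.2.** There is $M$ such that $\pi_\beta x\doteq\pi_\beta y$ whenever the curve $\beta$ is at distance at least $M$ from $[x,y]$.

*Proof.* If a curve $c$ has $d_C(c,\beta)\ge3$, then $\beta\cup c$ is a marking, so $\pi_\beta c$ is defined. Disjoint such curves have close gates by Lemma 2.1(b).

Take nonseparating curves $a\subset x$ and $b$ disjoint from $\beta$. Let $c\in L(b,a)$ be far from $\beta$. Let $e$ be the component of $c\setminus\beta$ containing its arc of $b$.

The graph $\beta\cup(c\setminus e)$ is a marking. Otherwise a boundary curve of its neighbourhood would miss $\beta$ and meet $c$ at most twice. This marking lies in both $\beta\cup c$ and $\beta\cup x$, so $\pi_\beta c\doteq\pi_\beta x$.

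Choose such curves $c_x,c_y$, for $x$ and for $y$, at distance about $M_1$ from $\beta$. If $M\gg M_1$, hyperbolicity bounds $d_C(c_x,c_y)$ independently of $M_1$. For large $M_1$, a geodesic between them stays at distance at least 3 from $\beta$. Hence $\pi_\beta c_x\doteq\pi_\beta c_y$. ∎

## 4. Models for the groups

**Proposition 4.1.** There is a map $\rho:X\to X$ whose image $Y$, with the metric $d$, is quasi-isometric to $G$, such that:

(a) $\rho$ is coarsely Lipschitz for both $d$ and $d_C$;

(b) $\rho h\rho x\doteq\rho hx$, uniformly in $h\in H$ and $x\in X$;

(c) $x$ and $\rho x$ have uniformly close images in $\mathcal C$.

*Proof for $E=\emptyset$.* Take $\rho=\mathrm{id}$. By [MRo] and finite generation of the mapping class group, $G$ is generated by an arbitrarily small open CB neighbourhood $V$ of the identity together with finitely many PL translates of $V$. Since $H$ is dense, a PL product of $m$ elements of these open sets is also a product of $m$ PL elements of them.

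The group $H$ has finitely many orbits of edges in $X$. Spine stabilizers are bounded in $G$. Indeed, up to finite index, their elements are products of homeomorphisms of the edges (coned over the face) and homeomorphisms of the face fixing its boundary. These groups are bounded [MRo]. It remains to show that a small $t\in H$ moves a fixed spine $x$ boundedly.

Fix a spine $x^*$ transverse to $x$. Around each crossing $p$, fix a small disc $D_p$ and a short arc $\tau_p\subset x^*$ in its interior. For small $t$, we have $\tau_p\subset tD_p$ and $tx\cap x^*\subset\bigcup\tau_p$.

In each $tD_p$, shortcut $tx$ along $\tau_p$ between its first and last crossing. This gives a spine $x''$ with $|x''\cup x^*|$ bounded. Both $x''$ and $tx$ have bounded union with the marking $(tx\setminus\bigcup tD_p)\cup\bigcup t\partial D_p$. So $tx\doteq x^*$.

*Proof for $E\ne\emptyset$.* Let $\kappa:X\to X_0$ be the quotient by isotopy in $\Sigma$. Then $G$ acts on the connected graph $X_0$ with open stabilizers and finitely many orbits of edges.

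A stabilizer is virtually a product of two subgroups supported in small discs. Such a subgroup is conjugate into every identity neighbourhood, so it is CB. Hence $G$ is CB-generated and quasi-isometric to $X_0$.

Choose representatives $\beta^*$ of the countably many isotopy classes of curves, pairwise in minimal position. For each vertex $\xi\in X_0$, choose a finite system $\mu(\xi)$ of classes filling a regular neighbourhood of $\xi$. Take these to be translates of finitely many systems. Let $j(\xi)$ be a spine in the union of their representatives.

Adjacent vertices give systems with bounded intersection numbers, so $j$ is Lipschitz. By (F) and the Alexander method, $\mu(\xi)$ determines this union up to finitely many isotopy classes. So $\kappa j$ is boundedly close to the identity.

Put $\rho=j\kappa$. Properties (b), (c) and the first half of (a) follow. If $|x\cup\beta|$ is bounded, then so is $|\rho x\cup\beta^*|$. This gives the second half of (a). ∎

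On $Y$, the pseudometric $d_C$ is coarsely the one induced by the action of $G$ on the curve graph named in Theorem C. For $E=\emptyset$ this follows by PL approximation. For $E\ne\emptyset$ it holds because $\beta\mapsto\beta^*$ embeds the non-peripheral curve graph isometrically in $C$.

The following estimate is the twisting argument of [BQR].

**Lemma 4.2.** Let $T_i$ be positive Dehn twists in disjoint annuli of $\Sigma$ whose cores are curves, and let $T=\prod T_i^{k_i}$. Let $k$ be the sum of the $k_i$ over the cores in one isotopy class $\beta$. Then $|k|\lesssim d(x,Tx)$ and $|k|\lesssim d(\rho x,\rho Tx)$.

*Proof.* No marking can be isotoped off $\beta$, so every marking has an annular projection to $\beta$ in $\Sigma$. This projection depends only on the isotopy class and changes boundedly along edges of $X$. The map $T$ translates it by $k$, up to bounded error. ∎

## 5. Tightening chains

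Fix a nonprincipal ultrafilter $\omega$, scales $N=(N_n)\to\infty$ and a sequence of base spines. Let $\mathbf X$ be the asymptotic cone of $X$, and let $\mathbf Y=\rho\mathbf X$ when the base spines lie in $Y$.

When working in cones, graphs and curves mean sequences of such objects. Statements, including boundedness, hold $\omega$-almost surely. Write $x\approx y$ if $d(x,y)=o(N)$. The *class* $[x]$ consists of all markings and curves at bounded $d_C$-distance from $x$.

A *domain* is either $S$ or a compact connected subsurface of $S$ whose boundary components are curves.

A proper arc in a domain $W$ is *trivial* if it cuts off a disc missing $P$. If $W$ is itself a disc, we instead require the cut-off disc to miss $E$.

A *cut* of $W$ is either a nontrivial proper arc missing $E$, or a curve in the interior of $W$ that is not isotopic in $S\setminus P$ to a component of $\partial W$. A domain in $W$ that misses a cut is not isotopic to $W$ relative to $P$.

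A *chain* in $W$ is a sequence of cuts $a_0,\dots,a_m$, with $m$ and all $|a_i\cup a_{i+1}|$ bounded.

**Lemma 5.1.** Let $\Gamma=x\setminus\operatorname{int}W$, where $x\supset\partial W$ is a marking. Let $a_0,\dots,a_m$ be a chain in $W$, with $a_m$ contained in a marking $y$.

One can change $a_1,\dots,a_{m-1}$, moving each consecutive pair by an element of $H_P$ supported in $W$, so that for each $i<m$ there is a marking $z_i$ with
$$z_i\supset\Gamma\cup a_i\cup a_{i+1},\qquad z_i\doteq\pi_{\Gamma\cup a_i}y.$$

*Proof.* Choose any markings $z_i\supset\Gamma\cup a_i\cup a_{i+1}$ for $i<m$, and a gate $z_m=\pi_\Gamma y$ containing $a_m$. Choose them all equal to $\Gamma$ outside $W$. Put $u_i=\pi_{\Gamma\cup a_0}z_i$. Then $u_0\doteq z_0$ and $u_m\doteq\pi_{\Gamma\cup a_0}y$.

Fix $j\ge1$ and cut $S$ along $\Gamma\cup a_0\cup a_j$. This graph may have unbounded complexity, but it has boundedly many components. So each resulting surface has bounded topological type.

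Since $a_j$ lies in both $z_{j-1}$ and $z_j$, the parts of $u_{j-1}$ and $u_j$ off the cutting graph have bounded complexity. In particular, they lie in boundedly many of the resulting surfaces.

In each such surface, graphs of bounded complexity with given endpoints on the boundary have finitely many orbits relative to the boundary, $E$ and $P$. The two sets of endpoints also have finitely many relative positions. Hence some $h\in H_P$, supported in $W$ and fixing $\Gamma\cup a_0\cup a_j$ pointwise, makes $|hu_{j-1}\cup u_j|$ bounded. Apply $h$ to all $a_i,z_i,u_i$ with $i<j$.

Doing this for $j=1,\dots,m$ gives $z_0\doteq u_m$. Now repeat the process with the chain $a_1,\dots,a_m$, and so on. ∎

Fix markings $o$ and $y$. A graph $\Gamma$ is *based* if it lies in a marking $x\approx o$. In that case $\pi_\Gamma o\approx o$. A based graph is *active* if $\pi_\Gamma y\not\approx o$. By (G3), subgraphs of active graphs are active.

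**Corollary 5.2.** In Lemma 5.1, suppose $\Gamma$ is active and $\Gamma\cup a_0$ is based. Then $\Gamma\cup a_i$ is active for some term $a_i$ of the new chain.

*Proof.* If $\Gamma\cup a_i$ is based and not active, then $z_i\approx o$, so $\Gamma\cup a_{i+1}$ is based. Finally, $\pi_{\Gamma\cup a_m}y\doteq\pi_\Gamma y\not\approx o$. ∎

## 6. Quasi-isometries descend to the curve graph

For a curve $\beta$, put $d_\beta(x,y)=\lim_\omega d(\pi_\beta x,\pi_\beta y)/N$. This is a continuous pseudometric on $\mathbf X$. Corollary 5.2 with $W=S$, and Lemma 3.2, give respectively:

**(6.1)** If $y\in[o]$ and $y\not\approx o$, then $d_\beta(o,y)>0$ for some $\beta\in[o]$.

**(6.2)** If $y\in[o]$ and $d_\beta(o,y)>0$, then $\beta\in[o]$.

For a class $K$, let $\mathbf X_K$ be the closure of the set of points represented in $K$. Define $\mathbf Y_K$ in the same way using representatives in $Y\cap K$. A *block* is a connected set with more than one point and no cut point.

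The next result is an analogue of the description of pieces in [BKMM].

**Proposition 6.1.** The maximal blocks of $\mathbf Y$ are the nonempty sets $\mathbf Y_K$. Any two distinct points of $\mathbf Y_K$ have $d_\beta>0$ for some $\beta$, and every such $\beta$ lies in $K$. In particular, $\mathbf Y_K$ determines $K$.

*Proof.* **Step 1: each nonempty $\mathbf Y_K$ is a block.** This is the chain of commuting twists from [BQR].

Let $x,y\in Y\cap K$ represent points of the cone. Join them by a chain of curves, with $m\geq1$, whose consecutive terms are disjoint and non-isotopic. Apply Lemma 5.1, and put $z_{-1}=x$ and $z_m=y$. By (G1) and induction, each $z_i$ defines a point of the cone.

Choose thin annuli about the $a_i$, with twists $T_i$. Let $\Delta_i$ be the boundary of the $i$th annulus together with a spanning arc. Arrange that $\Delta_i$ has bounded union with each of $z_{i-1}$, $z_i$ and $T_i\Delta_i$. Gates for $\Delta_i$ can be chosen to meet this annulus exactly in $\Delta_i$, so $T_i$ moves them boundedly. Put
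$$B_i=\bigcup_{t\in\mathbb R}\rho\,T_i^{\lfloor tN\rfloor}\pi_{\Delta_i}(\mathbf X)\subset\mathbf Y_K.$$

This set is path connected. It carries a flow whose orbits are uniformly bi-Lipschitz lines, by Lemma 4.2. The intersection $B_i\cap B_{i+1}$ contains the plane spanned by the two twists at $\rho z_i$. In particular, no $B_i$ is a single orbit.

Fix $q\in B_i$. Every other point can be flowed to infinity, avoiding $q$, in at least one direction. Points off the orbit of $q$ can use either direction. Any compact path misses $q$ after flowing far enough. So $B_i\setminus\{q\}$ is connected.

Thus $\bigcup B_i$ is a block containing $x$ and $y$. Closures of blocks are blocks, so $\mathbf Y_K$ is a block. Omitting $\rho$ proves the same for $\mathbf X_K$.

**Step 2: if $y\not\approx y'$ and all $d_\beta(y,y')$ vanish, then a point of $\mathbf X$ separates $y$ from $y'$.**

Choose an intermediate marking $o$ that differs from both in the cone. By Lemma 2.2, both points lie in
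$$U=\{w\ne o:\ d_\beta(o,w)=0\text{ for all }\beta\in[o]\}.$$
This set is closed in $\mathbf X\setminus\{o\}$. By (6.1), its points have no representatives in $[o]$.

Let $w$ represent a point of $U$, and suppose that the Gromov product $(w|w')_o$ in $C$ is bounded. By Lemma 3.1, there is a marking $u\in[o]$, intermediate from $w$ to $w'$, such that $[u,w]$ and $[o,w']$ are more than $2M$ apart.

Let $\beta\in[o]$. If $\beta$ is $M$-far from $[u,w]$, then $d_\beta(u,w)=0$. Otherwise $d_\beta(o,w')=0$, so $d_\beta(w,w')=0$, and Lemma 2.2 again gives $d_\beta(u,w)=0$.

Thus $d_\beta(o,u)=0$ for all $\beta\in[o]$, and $u\approx o$ by (6.1). By Lemma 2.2, $d(w,o)\le c\,d(w,w')$ in the cone, with $c$ uniform.

So all points $w'$ near $w$ have $(w|w')_o$ unbounded, and they lie in $U$ by Lemma 3.2. Having unbounded Gromov product is therefore an equivalence relation on $U$ whose classes are open and closed in $\mathbf X\setminus\{o\}$. The points $y,y'$ are inequivalent, because $o$ is near $[y,y']$. This proves Step 2.

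Steps 1 and 2 and (6.2) show that distinct points of $\mathbf X_K$ are distinguished by some $d_\beta$, necessarily with $\beta\in K$.

**Step 3: every block $B\subset\mathbf Y$ lies in some $\mathbf Y_K$.** By Step 2, some $d_\beta$ is nonzero on $B$. Put $K=[\beta]$.

Suppose $\gamma\in K$ and $d_\gamma(y,y')>0$. By Lemmas 3.1 and 3.2, some intermediate marking lies in $K$. Hence $d(y,\mathbf X_K)\le c\,d(y,y')$.

It follows that all $d_\gamma$, $\gamma\in K$, vanish on the closure of each component $V$ of $\mathbf X\setminus\mathbf X_K$. So the frontier of $V$ is a single point, and any block meeting $V$ lies in $\overline V$. This is impossible for $B$. Hence $B\subset\mathbf X_K$.

Finally $B=\rho B\subset\mathbf Y_{\rho K}$, and (6.2) gives $\rho K=K$. ∎

*Proof of Theorem C.* Let $\Phi:Y\to Y'$ be a quasi-isometry, with quasi-inverse $\Psi$.

For a spine $x\in Y$ and an integer $N$, let $x^N=\rho T^Nx$, where $T$ is a twist in a thin annulus about a curve of $x$. Then $d(x,x^N)$ is comparable to $N$, and $d_C(x,x^N)$ is bounded.

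Choose $\beta$ maximizing $d(\pi_\beta\Phi x,\pi_\beta\Phi x^N)$. Let $z$ be an intermediate marking from $\Phi x$ to $\Phi x^N$ that is closest to $\beta$ in $C$. Put $\Phi_Nx=\rho z$. Then $d(\Phi_Nx,\Phi x)\lesssim N$. Define $\Psi_N$ likewise.

In every cone, $\Phi$ induces a homeomorphism and so preserves maximal blocks. Proposition 6.1 and Lemmas 3.1 and 3.2 identify the image block:
$$\Phi(\mathbf Y_{[x]})=\mathbf Y'_{[\Phi_Nx]}.$$

Arguing by contradiction with sequences, for each $b$ we obtain $A$ such that for all $N\ge A$:

- if $d(x,x')\le bN$ and $d_C(x,x')\le b$, then $d_C(\Phi_Nx,\Phi_Nx')\le A$, and likewise for $\Psi_N$;
- $d_C(\Psi_N\Phi_Nx,x)\le A$.

The $\rho$-images of suitable intermediate markings join $x$ to $x'$ in at most $d_C(x,x')+1$ steps of bounded $d_C$-length. They stay within $O(d(x,x')+1)$ of $x$. Hence, for large $N$, the map $\Phi_N$ is a $d_C$-quasi-isometric embedding on every set of $d$-diameter at most $N$, with constants independent of $N$.

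It remains to compare $\Phi_N$ with $\Phi$. Lift three independent pseudo-Anosov classes of $S\setminus P$ to $H_P$. Translating their forward orbits and applying $\rho$ gives, for each $x\in Y$, a map $\tau$ from an infinite tripod to $Y$ with centre $x$. By Proposition 4.1 and (R2), $\tau$ is uniformly Lipschitz for $d$ and a uniform quasi-isometric embedding for $d_C$.

By the local-to-global principle for quasi-geodesics, there is $N_0$ such that the maps $\Phi_N\tau$, $N\ge N_0$, are uniform $d_C$-quasi-isometric embeddings. They are at finite distance from one another. By the Morse lemma, their three lines are uniformly close, and hence so are their centres.

Therefore $d_C(\Phi_Nx,\Phi_{N_0}x)$ is bounded independently of $x$ and $N$, and so is $d_C(\Phi_Nx,\Phi x)$. Given $x,x'$, take $N\geq\max(N_0,d(x,x'))$. It follows that $\Phi$ is a quasi-isometry for $d_C$. ∎

## 7. Carrying twists over complexes

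Define two integers as follows.

| | $E=\emptyset$ | $E\ne\emptyset$, $g\ge2$ | $E\ne\emptyset$, $g=1$ |
|---|---|---|---|
| $\nu(\Sigma)$ | $2g-2$ | $2g-1$ | not used |
| $\lambda(\Sigma)$ | $2g-2$ | $2g$ | $1$ |

An *$r$-complex* is a finite simplicial complex $Q$ together with points $x_v\in Y$, one for each vertex $v$, such that $d(x_v,x_{v'})\le r$ along edges.

From now on, cones have a constant base point $o$ and scales $N_n=n$. Every $x_v$ then represents $o$.

A *$D$-field* on $Q$ is a continuous map $F:Q\to\mathbf Y\setminus\{o\}$ with the following property: if $q$ lies in a simplex with vertex $v$, then $F(q)$ has a representative in $Y$ within $d_C$-distance $D$ of $x_v$.

A simplicial map from a subdivision of $Q$ to $\mathcal C$, or to the flag complex of $C$, is *$D$-close* if it sends each simplex with vertex $v$ within distance $D$ of the image of $x_v$.

**Proposition 7.1.** Let $g\ge2$. For every $r$ there is $D$ such that every $r$-complex of dimension at most $\nu(\Sigma)$ has a $D$-field.

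We first need a distance estimate, proved by a surgery in the style of Kakimizu [Kak].

Let $\alpha,\beta$ be curves that are essential and isotopic in $S$. Their lifts $\tilde\alpha_e,\tilde\beta_e$ to the universal cover of $S$ are indexed by the edges $e$ of the same dual tree. Let $w(\alpha,\beta)$ be the largest distance between midpoints of edges $e,e'$ with $\tilde\beta_e\cap\tilde\alpha_{e'}\ne\emptyset$. Put $w=0$ for disjoint curves. Projecting to the tree shows that $w$ satisfies the triangle inequality up to an additive constant.

**Lemma 7.2.**

(a) $d_C(\alpha,\beta)\lesssim w(\alpha,\beta)$.

(b) If $|\alpha\cup x|$, $|\beta\cup x'|$ and $d(x,x')$ are bounded, then so is $w(\alpha,\beta)$.

*Proof.* (a) We may assume the curves are transverse. Put $k=w(\alpha,\beta)$. If $k=0$, then $\alpha\cup\beta$ does not fill $S$, so $d_C(\alpha,\beta)\le2$.

Otherwise, orient the curves compatibly. For each edge $e'$ at distance $k$ to the left of $e$, consider the arcs of $\tilde\alpha_{e'}$ on the right of $\tilde\beta_e$. They are compact. They meet no other lift of $\beta$, since such a lift would have index farther than $k$ from $e'$.

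These arcs therefore cut off discs from $S\setminus\beta$ on the right of $\beta$. Push $\beta$ off itself and across the outermost discs. The new curve is disjoint from $\beta$. It has none of these pairs of intersecting lifts, and no new pairs. Repeating on the other side lowers $w$. Now induct.

(b) Lifts of the faces of a spine tile the universal cover. For adjacent spines, each tile of one meets boundedly many tiles of the other. The same then holds for spines at bounded distance.

So a fundamental segment of $\tilde\beta_e$ meets boundedly many lifts of $\alpha$. Its image in the tree touches $e$, because $e$ is the fixed set of the corresponding deck transformation. This bounds $w$. ∎

*Proof of Proposition 7.1.* We first build a close map from $Q$ to the flag complex of $C$. All bounds depend only on $r$.

**Isotopy classes.** Write $x_v=h_v(x'_v)$, with $h_v\in H$ and $x'_v$ in a fixed finite set of spines. For adjacent $v,v'$, the class of $h_v^{-1}h_{v'}$ in the mapping class group of $S$ lies in a finite set.

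By (R1), the curve complex of the closed surface $S$ is $(2g-3)$-connected. So each finite subcomplex of dimension at most $2g-3$ contracts inside a larger finite subcomplex.

Induction on skeleta now gives a finite subcomplex $\mathcal F$, depending only on $r$, and a simplicial map $f$ from a subdivision of $Q^{(2g-2)}$ to this curve complex. It sends each simplex with vertex $v$ into $h_v\mathcal F$.

Fix representatives of the vertices of $\mathcal F$, pairwise in minimal position and missing a disc $D_0\supset E$. Call their images under $h_v$ the *reference curves* at $v$.

Each $(2g-1)$-simplex $\sigma$, which can occur only if $E\neq\emptyset$, is treated as follows. Extend $f$ by projection over a collar of $\partial\sigma$, and choose a vertex $v$ of $\sigma$. On the inner boundary of the collar, lift $f$ using the reference curves at $v$. Cone off this lift over the rest of $\sigma$, using the curve $h_v(\partial D_0)$.

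**Actual curves.** It remains to lift $f$ over the skeleton and the collars. For each simplex $\tau$ there, let $m_\tau$ be the reference multicurve for $f(\tau)$ at a vertex of the simplex of $Q$ carrying $\tau$.

By induction on dimension, we map $\tau$ to curves that are isotopic to components of $m_\tau$, with $w$ bounded. By Lemma 7.2(b), the map already defined on $\partial\tau$ has this property. We contract it by surgery, as in Hatcher [Hat].

Perturb $m_\tau$ to be transverse to the finitely many curves involved. Among the innermost bigons that any of them forms with $m_\tau$, choose one whose side on $m_\tau$ is minimal under inclusion. Let $\beta$ be its curve.

Push $\beta$ off itself and across the bigon, obtaining $\beta'$. Any of our curves disjoint from $\beta$ is also disjoint from $\beta'$, since otherwise it would form a smaller bigon. So replacing $\beta$ by $\beta'$ is a simplicial homotopy. It reduces intersections with $m_\tau$ and does not increase $w$.

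Eventually all the curves miss $m_\tau$, and we cone off to a component of $m_\tau$. By Lemma 7.2(a), the resulting map on $Q$ is uniformly close.

**Twisting.** Choose thin annuli about the finitely many image curves $\alpha$, disjoint whenever the curves are. Let $T_\alpha$ be the positive twists. If $q\in Q$ maps to $\sum t_\alpha\alpha$, put
$$F(q)=\Big(\rho\prod_\alpha T_\alpha^{\lfloor nt_\alpha\rfloor}o\Big)_n.$$

The twists over each simplex commute, so $F$ is continuous. It avoids $o$ by Lemma 4.2. Replacing $o$ by $x_v$ in the formula gives the same point of the cone. The resulting representative is uniformly $d_C$-close to $x_v$, because the multitwist fixes a curve close to $x_v$. ∎

## 8. From fields back to curves

**Proposition 8.1.** For every $D$ there is $D'$ such that every $r$-complex with a $D$-field has a $D'$-close map to $\mathcal C$.

Fix $y\in[o]$ with $y\not\approx o$. Call a domain $W$ *active* if $x\setminus\operatorname{int}W$ is active for some marking $x\approx o$ containing $\partial W$.

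This does not depend on the choice of such an $x$. Indeed, put $\Delta=W\cap\pi_{\partial W}y$. The gate in question is $(x\setminus W)\cup\Delta$, which is also $\pi_\Delta x$, and this is Lipschitz in $x$. By (G1), activity of $W$ is an open condition on $y\in\mathbf X$.

**Lemma 8.2.** Let $W$ be active. Suppose it has a chain $a_0,\dots,a_m$ with $\partial W\cup a_0$ based and $a_m\subset y$. Then $W$ contains an active domain that misses a cut of $W$.

*Proof.* Corollary 5.2 gives an active graph $\Gamma\cup a$, contained in some $x\approx o$. Let $z=\pi_{\Gamma\cup a}y$. For each face $R$ of $\Gamma\cup a$, put
$$x^R=(x\setminus R)\cup(z\cap R)=\pi_{x\setminus R}\,y.$$

Change $x$ into $z$ one face at a time. The step for $R$ goes from $\pi_\Theta x$ to $\pi_\Theta x^R$, where $\Theta$ is the current marking outside $R$. Since $z\not\approx o$, some $x^R\not\approx o$.

For this face, $x\setminus R$ is not a marking. So $R$ contains a curve, and it is a component of $\operatorname{int}W\setminus a$.

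Remove a thin collar from $R$ to get $W'$. A small disc bounded by a component of $\partial W'$ would contain either $W'$ or a component of $\partial W\cup a$. It would then contain a curve, which is impossible. So $W'$ is a domain.

The graph $\Gamma'=(x\cup\partial W')\setminus\operatorname{int}W'$ contains $x\setminus R$ and has bounded union with $x^R$. So $\pi_{\Gamma'}y\doteq x^R\not\approx o$, and $W'$ is active. ∎

The last paragraph also shows that slightly shrinking an active domain keeps it active.

Since $y\in[o]$, Lemma 8.2 with $W=S$ gives an active proper domain. Order the isotopy classes, relative to $P$, of active proper domains by inclusion. Strictly nested sequences have bounded length, so each class contains a minimal one.

The next proof follows Leininger's argument for Behrstock's inequality.

**Lemma 8.3.** Distinct minimal classes are disjoint up to isotopy relative to $P$.

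*Proof.* Suppose active domains $W,W'$ represent distinct minimal classes that are not disjoint. They are not nested, so neither boundary can be isotoped off the other domain. Hence $\partial W$ contains a cut $b$ of $W'$, and $\partial W'$ contains a cut $b'$ of $W$. By (G4), both $\partial W'\cup b$ and $\partial W\cup b'$ are based.

By (F), we may represent $y$ by a marking that is a union of boundedly many curves filling $S\setminus P$. Shrink $W,W'$ slightly so that everything is in general position. Then $y$ contains a nontrivial proper arc $e$ of $W$.

Suppose $e$ contains a nontrivial proper arc $e'$ of $W'$. Then $e'$ misses $b$, so $b,e'$ is a chain in $W'$. Lemma 8.2 contradicts the minimality of $W'$.

Otherwise, all proper arcs of $W'$ in $e$ are trivial. Remove from $W'$ the outermost discs that they cut off, together with a thin collar. The result $W''$ is isotopic to $W'$ relative to $P$.

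It is still a domain. Indeed, if a component of $\partial W'$ is inessential in $S$, then $W'$ is a disc or misses $E$, and in both cases the removed discs miss $E$.

The boundary $\partial W''$ misses $\partial W'$ and meets $e$ at most twice. It contains a cut $b''$ of $W$. So $b',b'',e$ is a chain in $W$, and Lemma 8.2 contradicts the minimality of $W$. ∎

*Proof of Proposition 8.1.* Let $\mathcal C^\omega$ be the ultrapower of $\mathcal C$, a finite-dimensional flag complex. For a proper domain $W$, let $\mathrm{St}(W)$ be the full subcomplex spanned by the vertices that can be isotoped off $W$. Put
$$\mathcal D(y)=\bigcup_{W\text{ active and proper}}\mathrm{St}(W).$$

It suffices to take the union over the minimal classes. By Lemma 8.3, any intersection of the corresponding subcomplexes is a cone, with apex a boundary curve of one of the domains. By the nerve lemma, $\mathcal D(y)$ is nonempty and contractible.

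Since activity is an open condition, $q\mapsto\mathcal D(F(q))$ is lower semicontinuous. In the barycentric $\ell^1$ metric, $\mathcal C^\omega$ is complete. Its subcomplexes are closed, and they are equi-locally contractible by straight-line homotopies in open stars.

So (R6) gives a continuous selection. A simplicial approximation of it sends each vertex $q$ of a subdivision of $Q$ into $\mathcal D(F(q))$.

Let $q$ lie in a simplex with vertex $v$. Let $y$ represent $F(q)$, with $d_C(x_v,y)\le D$. Each boundary curve $\beta$ of an active domain is active, so $d_\beta(x_v,y)>0$. By Lemma 3.2, $\beta$ is within $M$ of $[x_v,y]$. Thus $\mathcal D(F(q))$ lies within a distance $D'=D'(D)$ of the image of $x_v$.

The simplicial map involves only finitely many vertices. Its $n$th term is therefore a $D'$-close map to $\mathcal C$ for $\omega$-almost every $n$. ∎

## 9. The obstruction

Write $\lambda=\lambda(\Sigma)$. The next lemma adds distance control to a filtration argument of Harer.

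**Lemma 9.1.** A $\lambda$-cycle that bounds in $\mathcal C$ bounds in a uniform neighbourhood of its support.

*Proof.* The link of a multicurve is the join of the curve complexes of its complementary pieces. By (R1), a piece of Euler characteristic $\chi$ contributes homotopy dimension at most $-\chi-1$. So links have no reduced homology in degrees $\ge-\chi(S\setminus P)$. For $g\ge2$ this number is $\lambda$. For $g=1$, links have dimension at most $0$. In all cases, $H_\lambda$ of every link vanishes.

Let $z=\partial c$, and work in the barycentric subdivision. We arrange, by induction on $j$, that every vertex of $c$ with at most $j$ curves is within distance $j$ of $z$.

Let $\sigma$ be a vertex of $c$ with $j$ curves, at distance more than $j$ from $z$. By induction, its neighbours in $c$ all have more than $j$ curves. So its link in $c$ is a $\lambda$-cycle in the complex of multicurves properly containing $\sigma$. That complex is the subdivided link of $\sigma$, so the cycle bounds there. Replace the cone at $\sigma$ by this filling.

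The process ends after $\dim\mathcal C+1$ stages. ∎

**Proposition 9.2.** There is $r$ such that, for every $D$, some $r$-complex of dimension $\lambda+1$ has no $D$-close map to $\mathcal C$.

*Proof.* **An essential ball at infinity.** The boundary $\partial\mathcal C$ contains an embedded $(\lambda-1)$-sphere. For $g=1$ this is a pair of points. For $g\ge2$, take a hyperelliptic involution, exchanging the points of $P$ if $P\neq\emptyset$. Its quotient is a sphere with $2g+2$ or $2g+3$ special points. Now apply (R2) and (R3).

Since $\lambda-1\le3g+|P|-5$, the embedding extends, by (R2), to a map $b:B\to\partial\mathcal C$ of the unit ball $B\subset\mathbb R^\lambda$. Put $\Lambda=b(B)$. By Tietze's theorem, there is a continuous map $p:\Lambda\to\mathbb R^\lambda$ with $pb=\mathrm{id}$ on $\partial B$.

**The complex.** Fix a vertex $*$ of $\mathcal C$ and a large integer $R$. For $t\in B$ and an integer $k\geq0$, choose a vertex $c(t,k)$ at distance $k$ from $*$ with $(c(t,k)|b(t))_*\ge k-c_0$. Here $c_0$ depends only on hyperbolicity.

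Triangulate $B$ so finely that adjacent vertices $t,t'$ satisfy $|t-t'|<1/10$ and $(b(t)|b(t'))_*\ge3R$. Triangulate $Q_0=B\times[R,3R]$ with vertices $(t,k)$. Adjacent vertices then have uniformly close images $c(t,k)$.

Coarsely lift these images to the mapping class group of $S\setminus P$. Fill in the simplices by induction on dimension, combing each subdivided boundary to one of its vertices using (R4). This gives a subdivision $Q$ of $Q_0$, with a mapping class $\varphi_v$ at each vertex.

Adjacent $\varphi_v$ are uniformly close. Over each simplex of $Q_0$, their projections to $\mathcal C$ stay uniformly close to the corresponding $c(t,k)$.

To pass to $Y$, cover $E$ by two disjoint discs, each containing one point of $P$. Use no discs if $E=\emptyset$. Represent all vertices of $\mathcal C$ off these discs, pairwise in minimal position.

Fix a finite system $\mu$ filling $S\setminus P$. The representatives of $\varphi_v\mu$ form a marking. Let $x_v$ be its image under $\rho$. This makes $Q$ an $r$-complex, and the image of $x_v$ in $\mathcal C$ is uniformly close to $\varphi_v\mu$. None of the constants depends on $R$.

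**The degree argument.** Suppose $f$ is a $D$-close map. By Lemma 9.1, the cycle $f_*[\partial Q]$ bounds in the $D_1$-neighbourhood $\mathcal N$ of the points $c(t,k)$ with $(t,k)\in\partial Q_0$. Here $D_1$ depends on $D$ but not on $R$.

For each vertex $a$ of $\mathcal C$, choose $\xi_a\in\Lambda$ maximizing $(a|\xi_a)_*$ to within 1. Put
$$u(a)=\Big(p(\xi_a),\ \frac{d_{\mathcal C}(*,a)-2R}{R}\Big)\in\mathbb R^{\lambda+1},$$
and extend $u$ linearly over simplices.

Suppose $a$ is within $D_1+1$ of $c(t,k)$. Then $(\xi_a|b(t))_*\ge R-D_1-O(1)$. Since $p$ is uniformly continuous, for large $R$ the point $u(a)$ is within $1/10$ of $(pb(t),(k-2R)/R)$.

Hence $u(\mathcal N)$ misses the origin. Moreover, $uf|_{\partial Q}$ is homotopic, by straight lines avoiding the origin, to the inclusion of $\partial(B\times[-1,1])$. So $u_*f_*[\partial Q]$ is nonzero in $H_\lambda(\mathbb R^{\lambda+1}\setminus\{0\})$. This contradicts the fact that $f_*[\partial Q]$ bounds in $\mathcal N$. ∎

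*Proof of Theorems A and B.* Suppose the groups of $\Sigma$ and $\Sigma'$ are quasi-isometric, where $\Sigma'$ has genus $g'\ge2$. We claim that
$$\nu(\Sigma')\le\lambda(\Sigma).$$

Suppose not. Let $\Phi:Y\to Y'$ be a quasi-isometry, with quasi-inverse $\Psi$. Take $r$ from Proposition 9.2, and let $Q$ be any $r$-complex in $Y$ of dimension $\lambda(\Sigma)+1\le\nu(\Sigma')$.

By Proposition 7.1, its image under $\Phi$ has a field, with constant independent of $Q$. The map $\Psi$ induces a homeomorphism of pointed cones, and by Theorem C it is coarsely Lipschitz for $d_C$. So it carries this field to a $D$-field on $Q$, with $D$ independent of $Q$.

Proposition 8.1 then gives a $D'$-close map to $\mathcal C$, with $D'$ independent of $Q$. This contradicts Proposition 9.2 and proves the claim.

Now suppose $g<g'$. For homeomorphism groups, the claim gives $2g'-2\le2g-2$, a contradiction. For mapping class groups with $g\ge1$, it gives $2g'-1\le2g$, again a contradiction. Finally, $\mathrm{Map}(\Sigma_0)$ is bounded [MRa], while $\mathrm{Map}(\Sigma_{g'})$ is unbounded for $g'\geq1$ by Lemma 4.2. ∎
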